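\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Carath\'eodory Conjecture]{Sharp Forms of the\\ Carath\'eodory Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{{\bf Introduction}}

Carath\'eodory conjectured that a closed convex surface in Euclidean 3-space ${\mathbb E}^3$ has at least two umbilic points. In this paper we find the exact degeneracy, and the exact regularity, at which this ceases to be true:

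\vspace{0.1in}

\noindent{\bf Main Theorem.} {\it
\begin{enumerate}
\item[(i)] A $C^\infty$ immersed sphere in ${\mathbb E}^3$ whose umbilics all have order at most $7$ has at least two umbilics.
\item[(ii)] A tame $C^2$ immersed sphere in ${\mathbb E}^3$ has at least two umbilics.
\item[(iii)] Let $C^M$ be a non-quasianalytic Denjoy--Carleman class. The boundary of any convex body is a Hausdorff limit of closed strictly convex $C^M$ surfaces which have exactly one umbilic, of order $8$, and are real analytic away from it.
\end{enumerate}
In particular, the Carath\'eodory conjecture holds in a Denjoy--Carleman class if and only if the class is quasianalytic.}

\vspace{0.1in}

At an umbilic $p$ the principal curvatures $\kappa_1\geq\kappa_2$ agree, so the surface has an osculating sphere, possibly a plane. The {\it order} of $p$ is the order $m\in\{3,4,\dots,\infty\}$ to which the signed distance from this sphere, restricted to the surface, vanishes at $p$. A surface is {\it tame} if it is locally the graph of a function definable in an o-minimal expansion of the real field. Real analytic surfaces are tame, as are semialgebraic ones and those defined by finitely many polynomials, exponentials and logarithms \cite{DM}. Strictly convex means of positive Gauss curvature.

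Guilfoyle and Klingenberg \cite{GK} state the Conjecture as a theorem for all $C^{3+\alpha}$ strictly convex surfaces. That statement is false. In 2026 Alp\"oge, crediting Smith, announced a $C^\infty$ counterexample \cite{Al}, and Ando and Umehara \cite{AU} gave a simpler one with full proofs. These examples are perturbations of a round sphere, with an umbilic of infinite order. On the other hand, the Conjecture holds for real analytic surfaces by a theorem of Hamburger \cite{Ham}. The Main Theorem strengthens the results on both sides until they meet. Its proof uses none of them.

A solitary umbilic on a sphere has index $2$, so (i) and (ii) follow from bounds on the index. We show that an isolated umbilic of finite order $m\geq5$ has index at most $m/2-2$, and that an isolated umbilic on a tame $C^2$ surface has index at most $1$. We then construct umbilics attaining the first bound in every non-quasianalytic class. Finally, we insert these into an arbitrary closed surface and remove all other umbilics by corrugation, while controlling the principal curvatures. This determines every finite configuration of umbilics and indices that can occur, in each class and each genus.

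Section \ref{s:strategy} states these results and deduces the Main Theorem. The two index bounds are proved in sections \ref{s:finite} and \ref{s:tame}, and the local and global constructions occupy sections \ref{s:models} and \ref{s:global}. The last section relates the arguments to earlier work.

\section{{\bf Strategy and Proof}}\label{s:strategy}

We first reduce local questions about umbilics to questions about Hessians. The Main Theorem is then derived from four theorems whose proofs come later.

\subsection{Reformulation in terms of Hessians}

Write $z=x+iy=re^{i\theta}$, and for a real function $f(z)$ put
\[
Pf=f_{xx}-f_{yy}+2if_{xy}=4f_{\bar z\bar z}.
\]
The eigenvalues of the Hessian $\nabla^2f$ differ by $|Pf|$, and the eigen-direction of the larger one makes the angle $\frac12\arg Pf$ with the $x$-axis.

The {\it index} $i(p)\in\frac12{\mathbb Z}$ of an isolated umbilic is that of either field of principal directions. M\"obius transformations preserve principal directions, osculating spheres and orders, and multiply $\kappa_1-\kappa_2$ by a positive smooth function. In local questions we may therefore take $p=0$, with osculating plane $x_3=0$. The following correspondence is due to Ribaucour (see \cite[Appendix A]{AFU}).

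\begin{Prop}\label{p:rib}
Let $X=(X',X_3)$ be the position vector of such a $C^2$ surface and $n=(n',n_3)$ its upward unit normal. Set
\[
f=\frac{X_3}{1+n_3},\qquad z=X'-fn'.
\]
Then $z$ is a coordinate near $p$, and $f$ is a $C^2$ function of $z$ with vanishing $2$-jet at $0$. Principal directions correspond to eigen-directions of $\nabla^2f$, and $\kappa_1-\kappa_2$ is comparable to $|Pf|$. Every smooth $f$ with vanishing $2$-jet arises in this way, from the surface
\begin{equation}\label{e:rib}
X=(z,f)+fn,\qquad n=\frac{(-2\nabla f,\,1-|\nabla f|^2)}{1+|\nabla f|^2}.
\end{equation}
\end{Prop}

\begin{proof}
For a tangent vector $Y$ let $\Pi Y=Y'-Y_3n'/(1+n_3)$, so that $\langle n',\Pi Y\rangle=-Y_3$. Let $dn=-A\,dX$ and take $Y=(1+fA)dX$. Differentiation gives $df=Y_3/(1+n_3)$ and $dz=\Pi Y$. Thus $z$ is a $C^1$ coordinate and $\nabla f=-n'/(1+n_3)$, which is $C^1$. Differentiating again,
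\[
\nabla^2f=(1+n_3)^{-1}\,\Pi A(1+fA)^{-1}\Pi^{-1}.
\]
This proves the direct statements. Conversely, (\ref{e:rib}) is an immersion near $0$ with $\langle dX,n\rangle=0$, and it returns the given $f$ and $z$.
\end{proof}

Thus $2i(p)$ is the winding number of $Pf$ about $0$, and the order of $p$ is the order of vanishing of $f$. The zero set of $f$ is the intersection of the surface with its osculating sphere. If the surface is tame, then $f$ is definable near $0$.

\subsection{The index of an isolated umbilic}

\begin{Thm}\label{t:finite}
Let $p$ be an isolated umbilic of finite order $m$ on a $C^\infty$ surface. Then $i(p)\leq m/2-1$, and if $m\geq5$ then
\[
i(p)\leq \frac m2-2.
\]
\end{Thm}

Near an isolated umbilic $p$, a tame $C^2$ surface meets the osculating sphere in $p$ and finitely many arcs ending at $p$. Along each arc the intersection is everywhere transverse or everywhere tangential. Let $\nu(p)$ be the number of arcs, the tangential ones being counted twice.

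\begin{Thm}\label{t:tame}
An isolated umbilic $p$ on a tame $C^2$ surface satisfies
\[
i(p)\leq1-\frac{\nu(p)}4.
\]
\end{Thm}

Let $1=M_0\leq M_1\leq\cdots$ be a log-convex sequence. The {\it Denjoy--Carleman class} $C^M$ consists of the smooth functions which satisfy, on each compact set, bounds
\[
|\partial^\alpha f|\leq C^{n+1}n!\,M_n,\qquad n=|\alpha|.
\]
The analytic class is $M_n=1$, and the Gevrey class of order $s$ is $M_n=n!^{s-1}$. The class $C^M$ is closed under products and composition, and the inverse function theorem holds in it \cite{Ko}. A $C^M$ surface is locally the graph of a $C^M$ function.

The class is {\it quasianalytic} if it contains no non-zero germ which is {\it flat}, that is, has zero Taylor series. By the Denjoy--Carleman theorem \cite[Theorem 1.3.8]{Ho}, this happens exactly when $\sum n^{-1}M_n^{-1/n}=\infty$. In that case the restrictions of $C^M$ functions to compact boxes generate an o-minimal structure, by Rolin, Speissegger and Wilkie \cite{RSW}. Hence {\it surfaces of a quasianalytic class are tame.}

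\begin{Def}
A {\it $C^M$ model} is a germ of $C^M$ surface at an isolated umbilic $p$, analytic away from $p$, together with a $C^M$ function $\varphi$ on it which is positive and analytic away from $p$ and satisfies
\begin{equation}\label{e:gauge}
|\varphi|+|\nabla\varphi|+|\nabla^2\varphi|\leq C(\kappa_1-\kappa_2).
\end{equation}
\end{Def}

The function $\varphi$ measures how far the model can be perturbed without creating umbilics. M\"obius images of models are models.

\begin{Ex}\label{ex:poly}
For $f=|z|^4$ we have $Pf=8z^2$, so $i=1$ and $\nu=0$. For $f=|z|^2\RE z^j$ with $j\geq1$ we have $Pf=2j(j+1)z\bar z^{j-1}$, so $i=1-j/2$ and $\nu=2j$. Taking for $\varphi$ a high power of $|z|^2$, we obtain analytic models of every index $i\leq1$. They show that Theorem \ref{t:tame} is sharp, and that Theorem \ref{t:finite} is sharp for $m=3,4$.
\end{Ex}

Theorem \ref{t:finite} is also sharp for every other order:

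\begin{Thm}\label{t:model}
If $C^M$ is non-quasianalytic and $m\geq5$, there is a $C^M$ model of order $m$ and index $m/2-2$, with $\varphi$ flat at the umbilic.
\end{Thm}

\subsection{Prescribing the umbilics}

\begin{Def}
Let $X:S\rightarrow{\mathbb E}^3$ be a smooth embedding of a closed surface, with a chosen unit normal. An {\it $\eps$-modification} of $X$ is a smooth embedding $\tilde X$ with $\|\tilde X-X\|_{C^1}<\eps$ whose principal curvatures satisfy, at each point of $S$,
\[
\kappa_2-\eps<\tilde\kappa_2\leq\tilde\kappa_1<\kappa_1+\eps.
\]
\end{Def}

An $\eps'$-modification of an $\eps$-modification is an $(\eps+\eps')$-modification.

\begin{Thm}\label{t:global}
Let $X$ be a smooth embedding of a closed connected surface $S$, and let $C^M$ be a Denjoy--Carleman class. Given distinct points $p_1,\dots,p_N\in S$ and numbers $k_1,\dots,k_N\in\frac12{\mathbb Z}$, the following are equivalent:
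\begin{enumerate}
\item[(a)] $\sum k_j=\chi(S)$ and, if $C^M$ is quasianalytic, $k_j\leq1$ for all $j$;
\item[(b)] for every $\eps>0$ there is an $\eps$-modification of $X$ whose image is a $C^M$ surface, analytic away from the $p_j$, and whose umbilics are exactly the $p_j$, with $i(p_j)=k_j$.
\end{enumerate}
In {\rm (b)}, each umbilic with $k_j>1$ can be given the least possible order $2k_j+4$.
\end{Thm}

\subsection{Proof of the Main Theorem}

By the Poincar\'e--Hopf theorem, an immersed sphere with fewer than two umbilics has exactly one, of index $2$. If the sphere is smooth, Theorem \ref{t:finite} forces the order of this umbilic to be at least $8$. If the sphere is tame, Theorem \ref{t:tame} gives a contradiction. This proves (i) and (ii), and with them the Conjecture in every quasianalytic class.

For (iii), approximate the boundary of the body by a smooth strictly convex surface, and apply Theorem \ref{t:global} with $N=1$ and $k_1=2$. For small $\eps$ the resulting surface still has positive Gauss curvature, so it bounds a convex body by Hadamard's theorem. Its only umbilic has order $8$.\qed

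\section{{\bf Umbilics of Finite Order}}\label{s:finite}

In this section we prove Theorem \ref{t:finite}. Let $f$ be smooth, with leading homogeneous term $f_m$ of degree $m\geq3$, and suppose that $P=Pf$ has an isolated zero at $0$. Put $d=m-2$. Writing $f_m=\sum c_jz^{m-j}\bar z^j$, where $c_{m-j}=\bar c_j$, the leading term of $P$ is
\[
P_0=4\sum j(j-1)c_jz^{m-j}\bar z^{j-2}\neq0 .
\]

\subsection{Counting roots}

Rotate the coordinates $(x,y)$ so that $P_0(0,1)\neq0$. If $P_0$ is a constant times a power of a real linear form, arrange that this form is $y$. The Malgrange preparation theorem for complex-valued functions \cite[Theorem 7.5.5]{Ho} gives
\[
P=Uq,\qquad q=y^d+a_1(x)y^{d-1}+\dots+a_d(x),
\]
with $U$ and the $a_j$ smooth and $U(0)\neq0$. Since $q=P_0/U(0)+O(r^{d+1})$, the roots $\rho_j(x)$ of $q(x,\cdot)$ can be labelled so that
\[
\rho_j(x)/x\rightarrow t_j\qquad(x\rightarrow0),
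\]
where $t_1,\dots,t_d$ are the roots of $P_0(1,t)$.

For small $x\neq0$ no $\rho_j(x)$ is real. Let $n_+$ and $n_-$ be the numbers of roots with $\IM(\rho_j/x)<0$ for small $x>0$ and $x<0$, respectively. Going up a vertical line just to the right of $0$, the argument of $q$ increases by $\pi(d-2n_+)$. Going down a vertical line just to the left, it increases by $\pi(d-2n_-)$. As $q$ has no zero between the lines other than $0$,
\[
2i(p)=d-n_+-n_-.
\]
This gives $i(p)\leq m/2-1$. Rotation by $\pi$ exchanges $n_+$ and $n_-$, so it remains to prove that $n_+\geq1$ when $m\geq5$.

Assume from now on that $m\geq5$ and $n_+=0$.

\begin{Lem}
$P_0$ is a real multiple of $y^d$.
\end{Lem}

\begin{proof}
We have $\IM t_j\geq0$. The factor $y-t_jx$ is therefore a non-zero multiple of $z+\alpha_j\bar z$, where $\alpha_j=(t_j-i)/(t_j+i)$ has $|\alpha_j|\leq1$. Thus $P_0=8c_2\prod(z+\alpha_j\bar z)$ and $c_2\neq0$. Comparing coefficients of $z^2\bar z^{d-2}$,
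\[
8c_2\,e_{d-2}(\alpha_1,\dots,\alpha_d)=4d(d-1)\bar c_2,
\]
where $e_{d-2}$ is the elementary symmetric polynomial. So its modulus is $\binom d2$, the number of its terms, and all these terms are equal and of modulus $1$. Since $1\leq d-2<d$, the $\alpha_j$ are equal and of modulus $1$. By our choice of coordinates $P_0=cy^d$. Finally $c$ is real, because $\partial_z^2P_0=4(f_m)_{zz\bar z\bar z}$ is real.
\end{proof}

\subsection{The spread of the roots}

Multiply $f$ by a real constant so that $U(0)=1$. All the $t_j$ now vanish, so $\rho_j=o(x)$. Centre the roots by setting
\[
\gamma(x)=-\RE a_1(x)/d,\qquad Y=y-\gamma(x),\qquad \sigma_j=\rho_j-\gamma .
\]
Then $q=Y^d+b_1Y^{d-1}+\dots+b_d$ with smooth $b_j(x)$, and $b_1=-ih$, where $h=\sum\IM\sigma_j$. For $x>0$ every $\IM\sigma_j$ is positive. Hence $h>0$ and
\begin{equation}\label{e:spread}
-2\RE b_2=\sum(\RE\sigma_j)^2-\sum(\IM\sigma_j)^2+h^2\geq\sum(\RE\sigma_j)^2.
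\end{equation}

Let $u_j(x)$ be the Taylor coefficient of $Y^{d-j}$ in $P$ at $Y=0$. In the coordinates $(x,Y)$ we have $2\partial_z=\partial_x-\tau\partial_Y$, where $\tau=i+\gamma'$. The function $\partial_z^2P$ is real, and its coefficient of $Y^{d-3}$ yields
\begin{equation}\label{e:real}
\IM\left[u_3''-(d-2)(2\tau u_2)'+(d-2)\tau'u_2+(d-1)(d-2)\tau^2u_1\right]=0.
\end{equation}

For small $x_0>0$ put
\[
E=\max\{|\sigma_j(x)|\;:\;0\leq x\leq x_0,\ 1\leq j\leq d\},
\]
so that $0<E=o(x_0)$. The estimates below are uniform on $[0,x_0]$ as $x_0\rightarrow0$.

Taylor's formula, with the equivalence of norms on quartic polynomials, gives $\|g'\|\leq C(\delta^{-1}\|g\|+\delta^4\|g^{(5)}\|)$ for the supremum norm on $[0,x_0]$ and $0<\delta\leq x_0$. Taking $\delta=\sqrt{x_0E}$, we obtain for each fixed smooth function $g$
\begin{equation}\label{e:interp}
\|g'\|\leq o(1)\left(E^{-1}\|g\|+E^2\right).
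\end{equation}

Since $b_j=O(E^j)$, $U(x,\gamma(x))=1+o(1)$ and $\tau=i+o(1)$,
\[
\IM(\tau^2u_1)=(1+o(1))h+O(E^2),\qquad u_2=b_2+o(E^2),\qquad u_3=O(E^3).
\]
By (\ref{e:interp}), $u_3'=o(E^2)$. Integrating (\ref{e:real}) from $0$ to $x$ therefore gives
\[
(d-1)\int_0^x(1+o(1))\,h\;-\;2\RE b_2(x)=o(E^2).
\]
Both terms on the left are non-negative, so each is $o(E^2)$. From (\ref{e:spread}) we get $\RE\sigma_j=o(E)$. From (\ref{e:interp}) applied to $g=\int_0^xh$ we get $0\leq\IM\sigma_j\leq h=o(E)$. Hence $E=o(E)$, a contradiction. This proves Theorem \ref{t:finite}.\qed

\section{{\bf Umbilics on Tame Surfaces}}\label{s:tame}

In this section we prove Theorem \ref{t:tame}. Let $f$ be a definable $C^2$ function with vanishing $2$-jet at $0$, whose Hessian $H$ has distinct eigenvalues on a punctured disc. We work on the universal cover of the punctured disc. There the eigen-direction of the larger eigenvalue has a continuous angle $\phi$, which increases by $2\pi i(p)$ in one turn.

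\subsection{Division into sectors}

We use the following consequences of the monotonicity and cell decomposition theorems \cite[\S4]{DM}. A definable function of $r>0$ has constant sign (positive, negative or zero) for small $r$, and has a limit in $[-\infty,\infty]$ as $r\rightarrow0$. A definable function on the plane is $C^3$ off a closed definable set with empty interior. Given finitely many definable sets, a small punctured disc can be cut into open sectors by finitely many disjoint definable $C^3$ arcs
\[
\gamma_j(r)=re^{i\theta_j(r)},\qquad 0<r\leq r_0,
\]
so that each arc and each sector lies in, or is disjoint from, each of the sets. The function $r\theta_j'=r\IM(\gamma_j'/\gamma_j)$ is definable and $\theta_j$ is bounded, so $r\theta_j'\rightarrow0$.

On the universal cover, number the arcs so that $\theta_j<\theta_{j+1}$ and $\theta_{j+n}=\theta_j+2\pi$. Let $U_j$ be the sector between $\gamma_j$ and $\gamma_{j+1}$. Along $\gamma_j$ let $T$ be the unit tangent pointing away from $0$, let $N=iT$, and let
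\[
\omega_j=\phi-\theta_j-\arctan(r\theta_j')
\]
be the angle from $T$ to the eigen-direction of the larger eigenvalue. Then $H(T,N)$ has the sign of $\sin2\omega_j$. By subdividing repeatedly and shrinking $r_0$ we arrange that:
\begin{enumerate}
\item on each $U_j$ the function $f$ is $C^3$ and nowhere zero, and each of $\theta$ and $\phi$ varies by less than $1/10$;
\item on each $U_j$ the divergence of each continuous unit eigenvector field of $H$ has constant sign;
\item on each $\gamma_j$ the functions $f$ and $H(T,N)$ have constant sign, and $|r\theta_j'|<1/10$.
\end{enumerate}
For (1), note that $f$ cannot vanish on an open set, since $H\neq0$.

By (3) we can define $q_j\in\frac12{\mathbb Z}$ as follows, where $l$ is an integer:
\[
q_j=l\ \text{ if }\ \omega_j\equiv l\tfrac\pi2,\qquad q_j=l+\tfrac12\ \text{ if }\ l\tfrac\pi2<\omega_j<(l+1)\tfrac\pi2 .
\]
Then
\begin{equation}\label{e:period}
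q_{j+n}=q_j+4(i(p)-1).
\end{equation}

\subsection{Sectors in which the lines of curvature spread out}

\begin{Lem}\label{l:node}
If $q_j\leq l\leq q_{j+1}$ for an integer $l$, then $(-1)^lf>0$ on $U_j$.
\end{Lem}

\begin{proof}
Replacing $f$ by $-f$ shifts $\phi$ by $\pi/2$, so we may assume that $l$ is even. Write $U=U_j$, and let $e$ be the unit vector field with angle $\phi-l\pi/2$. It is continuous on $\overline U\setminus\{0\}$ and $C^1$ on $U$. It is an eigenvector field for the larger eigenvalue $\kappa$ of $H$; call the smaller one $\mu$. Differentiate $He=\kappa e$ in the perpendicular direction $e^\perp$ and take the $e^\perp$ component. By the symmetry of third derivatives we obtain the Codazzi equation
\begin{equation}\label{e:codazzi}
e(\mu)=(\kappa-\mu)\dv e .
\end{equation}

The angle from the radial direction to $e$ is less than $1/10$ on $\gamma_j$ and greater than $-1/10$ on $\gamma_{j+1}$. By (1) it has modulus at most $3/10$ throughout, so $e(r)>1/2$. The hypothesis now says that along each of the two sides of $U$, the field $e$ is either everywhere tangent or points strictly outwards.

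Let $\Phi\geq0$ be continuous on $\overline U$ and $C^1$ on $U$, and suppose that $\dv(\Phi e)$ does not take both signs. Apply the divergence theorem to slightly narrower sectors with their tips removed, and let these exhaust $U$. We find
\begin{equation}\label{e:flux}
\int_U\dv(\Phi e)\;\geq\;\frac12\int_{\overline U\cap\{r=r_0\}}\Phi\;\geq\;0 .
\end{equation}
With $\Phi=1$, this and (2) show that $\dv e>0$ on $U$.

Next we claim that $\mu\geq0$ on $U$. Otherwise $\mu<-c$ somewhere in $U$, for some $c>0$. As $H(0)=0$, the compact set $\overline U\cap\{\mu\leq-c\}$ misses $0$, and on it $\kappa-\mu\geq b$ for some $b>0$. Let $\Psi(t)=\max(-t-c,0)^2\exp(-t/b)$. By (\ref{e:codazzi}),
\[
\dv(\Psi(\mu)e)=\left[\Psi'(\mu)(\kappa-\mu)+\Psi(\mu)\right]\dv e .
\]
For $t<-c$ we have $b\Psi'(t)+\Psi(t)<0$. So the divergence is negative where $\mu<-c$ and zero elsewhere, contradicting (\ref{e:flux}). The claim follows, and with it $\kappa>0$ on $\overline U\setminus\{0\}$.

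Now follow $-e$ from any point of $U$. The path cannot reach a side along which $e$ points strictly outwards. If it reaches a side tangent to $e$, continue along that side. As $e(r)>1/2$, the path arrives at $0$ after a finite length. Parameterize it by arclength $s$ from $0$. Then $\frac{d}{ds}\nabla f=\kappa e$ and $\nabla f(0)=0$, so
\[
\frac{df}{ds}=\int_0^s\kappa(t)\,\langle e(t),e(s)\rangle\,dt>0 .
\]
Hence $f>0$ at the starting point.
\end{proof}

\subsection{The count}

Suppose first that $f$ has no zeros on the punctured disc, say $f>0$. If $l$ is odd and $q_j\leq l$, then Lemma \ref{l:node} gives $q_{j+1}<l$. So $q_j$ is bounded above as $j\rightarrow\infty$, and $i(p)\leq1$ by (\ref{e:period}).

Otherwise the zero set consists of $0$ and some of the arcs $\gamma_j$. Along such an arc $\nabla f=f_NN$, so $\frac{d}{ds}f_N=H(T,N)$. Since $f_N\rightarrow0$ at the origin, $f_N$ has the sign of $\sin2\omega_j$. Put $\nu_j=1$ if $f_N\neq0$, and $\nu_j=2$ if $f_N\equiv0$. In the second case $HT=0$, and so $H(N,N)\neq0$.

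Let $\gamma_a$ and $\gamma_b$ be consecutive zero arcs, $a<b$, and suppose that $f>0$ between them. If $\nu_a=1$ then $f_N>0$ on $\gamma_a$, so $q_a\equiv\frac12$ modulo $2$. If $\nu_a=2$ then $H(N,N)>0$, so $N$ belongs to the larger eigenvalue and $q_a$ is odd. Arguing in the same way at $\gamma_b$,
\[
q_a\equiv\nu_a/2,\qquad q_b\equiv-\nu_b/2\qquad\pmod 2 .
\]
Write $q_a=l-1+\nu_a/2$ with $l$ odd. Then $q_a\leq l$, and repeated use of Lemma \ref{l:node} gives $q_b<l$. Hence $q_b\leq l-1-\nu_b/2$, that is,
\[
q_b-q_a\leq-(\nu_a+\nu_b)/2 .
\]
Replacing $f$ by $-f$ gives the same inequality when $f<0$ between the arcs. Summing over one turn and using (\ref{e:period}), we get $4(i(p)-1)\leq-\nu(p)$. This proves Theorem \ref{t:tame}.\qed

\section{{\bf Umbilics of Maximal Index}}\label{s:models}

In this section we prove Theorem \ref{t:model}. Fix a non-quasianalytic class $C^M$ and an integer $m\geq5$, and put $d=m-2$. The function $f$ will be a multiple of $y^m$ plus a flat term which oscillates as $r\rightarrow0$.

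\subsection{Flat functions in $C^M$}

\begin{Lem}\label{l:weight}
There is an analytic function $w$ on an interval $(0,r_0)$, with $\omega=-w'>0$, such that as $r\rightarrow0$
\[
w\rightarrow\infty,\qquad r\omega\rightarrow\infty,\qquad \omega=O(w^2),\qquad \omega'=O(\omega^2).
\]
Moreover, for every complex $\beta$ with $\RE\beta>0$, the functions
\begin{equation}\label{e:flat}
e^{-\beta w(r)}\qquad\text{and}\qquad\int_0^r(r-s)e^{-\beta w(s)}ds
\end{equation}
of $z=re^{i\theta}$ extend smoothly over $0$, are flat there, and lie in $C^M$ together with their first derivatives.
\end{Lem}

\begin{proof}
Let $\ell_0(t)=M_n^{-1/n}$ for $\log n\leq t<\log(n+1)$, $n\geq1$. This function is non-increasing by log-convexity, and integrable on $[0,\infty)$ by non-quasianalyticity. Put
\[
\ell(t)=\int_0^\infty\frac{\ell_0(s)\,ds}{\cosh((t-s)/10)},\qquad R(t)=\int_t^\infty\ell .
\]
Both are holomorphic for $|\IM t|<2$, and $R$ decreases to $0$ along the real axis. The addition formula for $\cosh$ gives
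\begin{equation}\label{e:ell}
|\ell(t+h)-\ell(t)|\leq\tfrac18|h|\,\ell(t)\qquad(t\in{\mathbb R},\ h\in{\mathbb C},\ |h|\leq1).
\end{equation}
On the real axis, therefore, $|\ell'|\leq\ell/8$ and $R\geq8\ell$. Also $\ell(t)\geq\ell_0(t)/2$ for $t\geq1$.

Define $w$ by $w(R(t))=e^t$ for $t>1$. Then $\omega=w/\ell$ and $1/\ell=O(w)$, and the four asymptotic statements follow.

By (\ref{e:ell}) and Rouch\'e's theorem, for $|\zeta|<\ell(t)/2$ the equation $R(t+h)=R(t)+\zeta$ has exactly one solution with $|h|<1$. It is holomorphic in $\zeta$ and satisfies $|h|\leq2|\zeta|/\ell(t)$. Now take a point with $r=R(t)$, and the polydisc in ${\mathbb C}^2$ of radius $\rho\ell(t)$ about it, with $\rho$ small. On this polydisc $\sqrt{x^2+y^2}$ is holomorphic and changes by $O(\rho\ell)$, so $w$ is holomorphic and changes by a factor $1+O(\rho)$. Choose $\rho$ small, depending only on $\beta$. Then both functions (\ref{e:flat}) are holomorphic on the polydisc and bounded by $Ce^{-2bw}$, where $b=\RE\beta/4$ and $w=e^t$.

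By Cauchy's estimates and $1/\ell=O(w)$, their derivatives of orders $n$ and $n+1$ at the centre are bounded by
\[
C^{n+1}n!\,\ell^{-n}e^{-bw}.
\]
For each $n$ this tends to $0$ with $r$, which gives smoothness and flatness. For $n\geq3$,
\[
1/\ell(t)\leq2M_n^{1/n}\max(1,w/n).
\]
Indeed, for $t\leq\log n$ we use $\ell\geq\ell_0/2$, and from there on $|\ell'|\leq\ell$. Since $(w/n)^ne^{-bw}\leq b^{-n}$, the $C^M$ bounds follow.
\end{proof}

\subsection{A loop of polynomials}

Let
\[
p(Y)=(Y^2+1)\prod_{j=1}^{d-2}(Y-j),\qquad c(\Theta)=c_0\sin\Theta .
\]
Fix $c_0>0$ so small that $p-c(\Theta)$ always has $d-2$ simple real roots, and a non-real root $\rho(\Theta)$ near $i$ which is continuous and $2\pi$-periodic in $\Theta$.

\begin{Lem}\label{l:loop}
There is a real polynomial $Q(\Theta,Y)$ of degree at most $d-1$ in $Y$, whose coefficients are trigonometric polynomials in $\Theta$ of mean zero, such that $Qp'>0$ at every real root of $p-c(\Theta)$.
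\end{Lem}

\begin{proof}
Write
\[
\frac{p(Y)-p(\rho)}{Y-\rho}=\sum_{j=0}^{d-1}\rho^jp_j(Y).
\]
The real polynomial $p_j$ has degree $d-1-j$, so $p'=\sum\alpha_jp_j$ for some real $\alpha_j$. As $\rho(\Theta)$ takes infinitely many values, the functions $1,\rho,\dots,\rho^{d-1}$ of $\Theta$ are linearly independent over ${\mathbb C}$. Hence there is a continuous periodic complex function $g$ such that $g\rho^j$ has mean $-\alpha_j$ for each $j$. The polynomial
\[
p'(Y)+\RE\left[g(\Theta)\,\frac{p(Y)-c(\Theta)}{Y-\rho(\Theta)}\right]
\]
has mean zero in $\Theta$ and equals $p'$ at the real roots of $p-c(\Theta)$. To obtain $Q$, replace its coefficients by Fej\'er means of high order.
\end{proof}

Choose a real polynomial $F_0(Y)$ with $F_0''=p$. Because $Q$ has mean zero, there is a real polynomial $G(\Theta,Y)$ of degree at most $d$ in $Y$, with trigonometric polynomial coefficients, such that $G_{\Theta Y}=Q$. Put
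\[
F=F_0+\eta G,\qquad W=F_{YY}-c,\qquad J=\Lambda\eta Q+(m-1)F_Y-YF_{YY}.
\]
The polynomial $W(\Theta,\cdot)$ is monic of degree $d$. Fix $\eta>0$ so small that it always has exactly $d-2$ real roots, all simple, with $QW_Y>0$ at each. Then fix $\Lambda$ so large that
\begin{equation}\label{e:JW}
JW_Y>0\qquad\text{at every real root of }W.
\end{equation}

\subsection{The model}

With $w$ as in Lemma \ref{l:weight}, let $\delta=e^{-w(r)}$, $\Theta=-\Lambda w(r)$ and $Y=y/\delta$. Define
\[
f=\Phi(r,y)+f_*(r),\qquad \Phi=\delta^mF(\Theta,Y),\qquad f_*(r)=\int_0^r(r-s)\,\delta(s)^dc(\Theta(s))\,ds .
\]
Then
\begin{equation}\label{e:expand}
\Phi=\frac{y^m}{m(m-1)}+\sum_{k<m}\delta^{m-k}T_k(\Theta)\,y^k
\end{equation}
for trigonometric polynomials $T_k$. By Lemma \ref{l:weight}, $f$ and $\nabla f$ lie in $C^M$, and $f$ is analytic away from $0$ and vanishes there to order exactly $m$. So (\ref{e:rib}) is a $C^M$ surface, analytic away from an umbilic of order $m$.

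Treating $r$ and $y$ as independent variables in $\Phi$, the chain rule gives
\begin{equation}\label{e:Pf}
Pf=-\Phi_{yy}+2ie^{i\theta}\Phi_{ry}+e^{2i\theta}B,\qquad B=(\partial_r^2-r^{-1}\partial_r)(\Phi+f_*).
\end{equation}
Here $\Phi_{yy}=\delta^dF_{YY}$ and $\Phi_{ry}=\omega\delta^{d+1}J$. Put $s=\delta+|y|$. From (\ref{e:expand}) and Lemma \ref{l:weight},
\[
|\Phi_{ry}|\leq C\omega\delta s^d,\qquad |\Phi_{rr}|+r^{-1}|\Phi_r|\leq C\omega^2\delta s^{d+1},
\]
and $\omega^2\delta$, $\omega\delta$ and $\delta/r$ all tend to $0$ with $r$. Since $(r\delta^d)'=(1+dr\omega)\delta^d$ and $r\omega\rightarrow\infty$, we also have $f_*'=o(r\delta^d)$. Hence $B=\delta^dc+o(s^d)$. As $\delta^d|e^{2i\theta}-1|=2\delta^d|y|/r=o(s^d)$, it follows that
\begin{equation}\label{e:main}
-Pf=\delta^d\left[W(\Theta,Y)+o\big((1+|Y|)^d\big)\right].
\end{equation}
Where $x>0$ and $Y$ is bounded, $\cos\theta\rightarrow1$ and $B\sin2\theta=O(\delta^{d+1}/r)$. There the imaginary part of (\ref{e:Pf}) gives the finer estimate
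\begin{equation}\label{e:imag}
\IM(-Pf)=-2\omega\delta^{d+1}\left[J(\Theta,Y)+o(1)\right].
\end{equation}

Traverse the right half of a small circle anticlockwise. Then $\Theta$ is constant and $Y$ increases from $-r/\delta$ to $r/\delta$. Surround the $d-2$ real roots of $W$ by disjoint intervals of a fixed small length, on which $JW_Y$ is bounded below by a positive constant, as (\ref{e:JW}) allows.

Outside the intervals, (\ref{e:main}) gives $-Pf=\delta^dW(1+o(1))$. Across an interval on which $W_Y>0$, the function $-Pf$ passes from near the negative real axis to near the positive one, and by (\ref{e:imag}) it does so through the lower half-plane. Across an interval on which $W_Y<0$, it passes from positive to negative through the upper half-plane. In both cases it does not vanish and its argument increases by $\pi+o(1)$.

Since $f$ is even in $x$, we have $Pf(-x,y)=\overline{Pf(x,y)}$, and the left half of the circle contributes the same amount. So the umbilic is isolated, $Pf$ has winding number $d-2$, and the index is $m/2-2$. The same estimates show that $|Pf|\geq C^{-1}\delta^{d+1}$, so the flat function $\varphi=\delta^{d+2}$ satisfies (\ref{e:gauge}). This proves Theorem \ref{t:model}.\qed

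\section{{\bf Existence Results for Closed Surfaces}}\label{s:global}

In this section we prove Theorem \ref{t:global}. We use the following profile. For each $\delta>0$ there is a smooth even $1$-periodic function $a$ of mean zero, with $-\delta\leq a\leq1$, which equals $1$ within some distance $\delta'>0$ of the integers. Let $A$ be the even periodic function with $A''=a$ and $A(0)=0$.

\subsection{Removing umbilics}

Let $L$ be a smooth line field on an open set $\Omega\subset S$. For a smooth embedding $X$, let $h_{ab}$ be the second fundamental form in a local orthonormal frame whose first vector lies in $L$. Define
\[
Z(X)=\{\,h_{12}=0,\ h_{11}\leq h_{22}\,\}\subset\Omega .
\]
This set is closed in $\Omega$ and contains all the umbilics in $\Omega$.

\begin{Lem}\label{l:corrugate}
Let $(x,y)$ be coordinates on an open set $D\subset\Omega$ which are orthogonal for $X$, with $\partial_x\in L$. Let $E\subset D$ be compact, and let $K$ be closed in $\Omega$ and disjoint from $Z(X)$. For every $\eps>0$ there is an $\eps$-modification $\tilde X$, equal to $X$ outside a compact subset of $D$, such that $Z(\tilde X)$ is disjoint from $K\cup E$.
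\end{Lem}

\begin{proof}
Write the metric as $g_1^2dx^2+g_2^2dy^2$, use the frame $\partial_x/g_1,\partial_y/g_2$, and put $\eta=\eps/3$. Choose a smooth function $0\leq\psi\leq1$ with compact support in
\[
(D\setminus K)\cap\{\,|h_{12}|<\eta,\ h_{22}-h_{11}+\eta>0\,\},
\]
equal to $1$ near the closure of an open set $G\supset E\cap Z(X)$. Let
\[
\xi=\psi\,(h_{22}-h_{11}+\eta)\geq0 .
\]
On the compact set $E\setminus G$, the number $h_{11}-h_{22}+2ih_{12}$ stays at distance at least some $b>0$ from the ray $(-\infty,0]$. Choose the profile with $2\delta\max\xi<\min(\eta,b)$.

Let $B(s,t)$ be smooth with compact support in $(0,1)^2$, and equal to $st$ on $[\delta',1-\delta']^2$. For large $\lambda$, divide the coordinate plane into squares with corners at the points $(j/\lambda,k/\lambda)$. On each square that meets $\overline G$, put
\[
v=\pm\lambda^{-5/2}B(\lambda x-j,\lambda y-k).
\]
Here $(j/\lambda,k/\lambda)$ is the lower left corner, and the sign is chosen so that $\pm h_{12}\geq0$ at that corner. Put $v=0$ elsewhere. Define
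\[
\tilde X=X+un,\qquad u=\lambda^{-2}\xi\left(g_1^2A(\lambda x)-g_2^2A(\lambda y)\right)+v .
\]
For large $\lambda$ the support of $u$ lies in that of $\psi$, so nothing changes near $K$.

We have $\|u\|_{C^1}=O(\lambda^{-1})$ and $\|u\|_{C^2}=O(1)$. So the metric, the normal and the adapted frame change by $O(\lambda^{-1})$, and the second fundamental form changes by the coordinate Hessian of $u$, up to $O(\lambda^{-1})$. Thus
\begin{align*}
\tilde h_{11}&=h_{11}+\xi a(\lambda x)+O(\lambda^{-1/2}),\\
\tilde h_{22}&=h_{22}-\xi a(\lambda y)+O(\lambda^{-1/2}),\\
\tilde h_{12}&=h_{12}+v_{xy}/(g_1g_2)+O(\lambda^{-1}).
\end{align*}
We check that, for large $\lambda$, no point of $E$ lies in $Z(\tilde X)$.

At a point of $G$ where $\lambda x$ or $\lambda y$ is within $\delta'$ of an integer,
\[
\tilde h_{11}-\tilde h_{22}\geq\eta-\delta\xi-O(\lambda^{-1/2})>0 .
\]
At any other point of $G$ we have $v_{xy}=\pm\lambda^{-1/2}$, while $\pm h_{12}\geq-O(\lambda^{-1})$ with the same sign. So $\tilde h_{12}\neq0$ there. On $E\setminus G$, the number $h_{11}-h_{22}+2ih_{12}$ changes by a real quantity which is at least $-2\delta\max\xi>-b$, plus $O(\lambda^{-1/2})$. It therefore stays off the ray $(-\infty,0]$.

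Finally, on the support of $\psi$ and up to $O(\lambda^{-1/2})$, both $\tilde h_{11}$ and $\tilde h_{22}$ lie in $[h_{11}-\eta,h_{22}+\eta]\subset[\kappa_2-\eta,\kappa_1+\eta]$, and $|\tilde h_{12}|\leq\eta$. Up to the same error, the new principal curvatures lie in $[\kappa_2-2\eta,\kappa_1+2\eta]$. So $\tilde X$ is an $\eps$-modification.
\end{proof}

\begin{Prop}\label{p:remove}
If $Z(X)$ is compact, then for every $\eps>0$ there is an $\eps$-modification of $X$ which has no umbilics in $\Omega$ and equals $X$ outside a compact subset of $\Omega$.
\end{Prop}

\begin{proof}
Let $V\subset\Omega$ be a compact neighbourhood of $Z(X)$. Straightening $L$, shearing and rescaling, we find about each point of $V$ a coordinate square $[-3,3]^2\subset\Omega$ in which $L$ is spanned by $\partial_x$, and $L^\perp$ by $\partial_y+s\partial_x$ with $|s|<1/2$. Finitely many of the inner squares $[-1,1]^2$, say $E_1,\dots,E_k$, cover $V$.

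The inequalities $|s|<1/2$ persist for every embedding sufficiently $C^1$-close to $X$. For such an embedding, replace $x$ by the function which is constant along $L^\perp$ and agrees with $x$ on $y=0$. This gives orthogonal coordinates near $E_j$, as required in Lemma \ref{l:corrugate}. Apply the lemma for $j=1,\dots,k$ in turn, with small enough errors, taking
\[
E=E_j,\qquad K=(\Omega\setminus\operatorname{int}V)\cup E_1\cup\dots\cup E_{j-1}.
\]
After the last step the set $Z$ is empty.
\end{proof}

\subsection{Proof of Theorem \ref{t:global}}

That (b) implies (a) follows from the Poincar\'e--Hopf theorem and Theorem \ref{t:tame}. Assume (a). For each $j$ take a $C^M$ model of index $k_j$, from Example \ref{ex:poly} if $k_j\leq1$, and from Theorem \ref{t:model} with $m=2k_j+4$ otherwise. We modify $X$ in three steps, each with arbitrarily small error.

\vspace{0.1in}
\noindent{\it Step 1: inserting the models.}
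Near $p_j$ the surface is the graph of a function $g$ over its tangent plane, with $\nabla^2g(0)=\operatorname{diag}(\kappa_1,\kappa_2)$, the curvatures being taken at $p_j$. Add to $g$ the function
\[
(\kappa_1-\kappa_2)\,\psi\,\lambda^{-2}A(\lambda y),
\]
where $0\leq\psi\leq1$ is a cut-off equal to $1$ near $0$. Take the support of $\psi$ small and then $\lambda$ large. On this support the new gradient is then small, and the new Hessian is close to $\operatorname{diag}\big(\kappa_1,\kappa_2+(\kappa_1-\kappa_2)\psi a(\lambda y)\big)$. For small $\delta$ we have a modification with small error, for which $p_j$ is an umbilic.

Keep the name $g$ for the new function. A M\"obius image of the model is the graph of a function $g^*$ with the same $2$-jet as $g$ at $0$. Replace $g$ by $g+\psi(\cdot/\rho)(g^*-g)$. This change tends to $0$ in $C^2$ as $\rho\rightarrow0$, and the surface now agrees with a model near each $p_j$.

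\vspace{0.1in}
\noindent{\it Step 2: removing the other umbilics.}
On small punctured discs about the $p_j$, let $L$ be the principal direction of $\kappa_1$. As $S$ is connected and orientable, the only obstruction to extending $L$ over $\Omega=S\setminus\{p_1,\dots,p_N\}$ is the number $\chi(S)-\sum k_j$, which vanishes. Choose a smooth extension. On the punctured discs $h_{11}>h_{22}$, so $Z(X)$ is compact. Proposition \ref{p:remove} gives a smooth surface $S'$ which agrees with the models near the $p_j$ and has no other umbilics.

\vspace{0.1in}
\noindent{\it Step 3: regularity.}
Write $S'$ as the normal graph of a function $u$ over a nearby closed analytic surface $S_0$, and identify the two by the normal projection. On small disjoint discs $D_j$ about the $p_j$, the function $u$ and the functions $\varphi$ of the models are $C^M$, and analytic away from $p_j$.

We need the following fact. Let $v$ be smooth on $\Omega$ and analytic on each $D_j\setminus\{p_j\}$. Then there is $H\in C^\infty(S_0)$, analytic on each $D_j$ and arbitrarily small in $C^2$, such that $v+H$ is analytic on $\Omega$.

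Indeed, the sheaf of real analytic functions on $S_0$ has vanishing first cohomology \cite{Ca}. So on the punctured discs $v=v_0-v_1$, with $v_0$ analytic on $\Omega$ and $v_1$ analytic on $\bigcup D_j$. The function $v_0-v$ extends smoothly to $S_0$, and we obtain $H$ by subtracting from it a close polynomial approximation.

Extend $\log\varphi$ smoothly over $\Omega$, after shrinking the discs, and apply this fact to it. Replacing $\varphi$ by $\varphi e^H$, we may assume that $\varphi$ is $C^M$ on $S_0$, is positive and analytic on $\Omega$, and satisfies (\ref{e:gauge}) everywhere. Now apply the fact to $v=u/\varphi$. The function $\tilde u=u+\varphi H$ is analytic on $\Omega$ and $C^M$ on $S_0$.

The principal curvatures of a normal graph are locally Lipschitz functions of its $2$-jet. So by (\ref{e:gauge}), for $0\leq t\leq1$, passing from $u$ to $u+t\varphi H$ changes $\kappa_1-\kappa_2$ by at most $C\|H\|_{C^2}(\kappa_1-\kappa_2)$. For small $H$ all these graphs have exactly the umbilics $p_j$, and hence the same indices. Where $k_j>1$ the function $\varphi$ is flat, so the order remains $2k_j+4$. By Theorem \ref{t:finite} no smaller order is possible. The graph of $\tilde u$ is the required surface.\qed

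\section{{\bf Concluding Remarks}}

\noindent{\bf The analytic case}

For real analytic surfaces, the bound $i(p)\leq1$, often called Loewner's conjecture, is Hamburger's theorem \cite{Ham}. Its long proof was revisited by Bol \cite{Bo}, Klotz \cite{Kl}, Titus \cite{Ti} and Ivanov \cite{Iv}, and a simple proof is asked for in the comments to \cite[Problem 25]{Ga}. Section \ref{s:tame} contains one. What Theorem \ref{t:tame} adds to Hamburger's statement is the term $\nu(p)/4$ and the passage to tame surfaces that are only $C^2$.

This differentiability cannot be lowered to $C^1$. Ando, Fujiyama and Umehara \cite{AFU} give $C^1$ surfaces whose principal directions have an isolated singularity of arbitrarily high index. Their examples are built from powers and $\tanh$, and so are tame.

\vspace{0.1in}
\noindent{\bf Smooth umbilics}

Earlier work on the index of smooth umbilics includes that of Smyth and Xavier \cite{SX}, and Lazarovici's study of elliptic sectors \cite{La}. Gutierrez, Mercuri and S\'anchez-Bringas \cite{GMS} reduce umbilics satisfying a {\L}ojasiewicz inequality to the analytic case. Theorem \ref{t:finite} needs no such inequality. Together with Theorem \ref{t:model}, it shows that Loewner's bound holds for smooth umbilics of order at most $6$ and fails at order $7$.

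The examples of \cite{Al} and \cite{AU} are obtained from a doubly periodic function $F$ with $PF\neq0$, by composing with a negative power of $z$ or $\bar z$ and multiplying by a flat function. Those of section \ref{s:models} oscillate in one variable only. Lemma \ref{l:loop} is an averaging argument of the kind used in convex integration \cite{Gr}. It depends on the two non-real roots of the polynomial $p$, and these account for the difference between $m/2-1$ and $m/2-2$.

\vspace{0.1in}
\noindent{\bf Flexibility}

Proposition \ref{p:remove} is an $h$-principle in the sense of Gromov \cite{Gr}. The shape of the corrugation in Lemma \ref{l:corrugate} was suggested by the periodic function of Alp\"oge and Smith, which in the version of Ando and Umehara has the form $A(x)-A(y)+\sin x\sin y$. We replace the last term by separate small bumps, so that the construction can be localized and preserves convexity.

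The approximation in Theorem \ref{t:global} cannot be improved to approximation in $C^2$. An umbilic of non-zero index survives $C^2$-small perturbations, so every surface $C^2$-close to a triaxial ellipsoid has at least four umbilics.

\appendix
\section{Notation}

\noindent
\begin{tabular}{ll}
$\kappa_1\geq\kappa_2$ & principal curvatures\\
$i(p)$, $m$ & index and order of an umbilic; $d=m-2$\\
$\nu(p)$ & number of arcs on the osculating sphere, with multiplicity\\
$Pf$ & $f_{xx}-f_{yy}+2if_{xy}$\\
$C^M$ & Denjoy--Carleman class\\
$\varphi$ & function attached to a model, satisfying (\ref{e:gauge})\\
$Z(X)$ & set where the line field $L$ minimizes the normal curvature
\end{tabular}

\end{document}
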